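\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{An asymptotic Bertini theorem for hypersurfaces\\ with prescribed singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\p}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\bI}{\mathbf I}
\newcommand{\bJ}{\mathbf J}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\maketitle

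\section*{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n\geq 2$, and let
$L$, $M$ be line bundles on $X$, with $L$ ample. Put $L_d=M\otimes L^d$ and
$N_d=h^0(X,L_d)$. It is not known, even for $X=\p^2$, which collections of
isolated singularities occur on a divisor of $|L_d|$.

We consider singularities imposed by linear conditions in general position.
Let $R=\C[[x_1,\ldots,x_n]]$, with maximal ideal $\m$, and let
$I_1,\ldots,I_r\subset\m$ be ideals of finite colengths $|I_i|=\dim R/I_i$.
Take general points $P_1,\ldots,P_r$ of $X$ and general local coordinates at
each of them. Let $E\subset|L_d|$ be the system of divisors whose equation at
$P_i$ lies in $I_i$ for every $i$. Its expected dimension is
\[
e=\max\bigl(-1,\ N_d-1-\textstyle\sum|I_i|\bigr).
\]
To ask for a point of multiplicity $m$, one takes the ideal $\m^m$. To ask for
the analytic type of an isolated singularity $\{f=0\}$, one takes, following
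Greuel, Lossen and Shustin (see \cite{gls.survey}),
\[
I(f)=\{u\in R \mid (u,\partial_1u,\ldots,\partial_nu)\subset
(f,\partial_1f,\ldots,\partial_nf)\}.
\]

\begin{theorem}\label{main}
For every $\ell\geq1$ there is an integer $\mathbf d(\ell)$, depending also on
$X$, $L$ and $M$, with the following property. Suppose that
$d\geq\mathbf d(\ell)$ and that $|I_i|\leq\ell$ for all $i$.

Then $\dim E=e$. If $e\geq0$, a general divisor $D\in E$ is reduced,
irreducible and smooth outside $P_1,\ldots,P_r$, and its Milnor number at
$P_i$ is the smallest Milnor number of an element of $I_i$. Moreover:

$a)$ if $I_i=\m^{m_i}$, then $P_i$ is an ordinary point of multiplicity $m_i$
of $D$;

$b)$ if $I_i=I(f_i)$, then the germ $(D,P_i)$ is isomorphic to $\{f_i=0\}$.
\end{theorem}

A multiple point is ordinary if its projectivized tangent cone is smooth. For
bounded multiplicities and large $d$, we thus obtain a complete answer in
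every dimension. An irreducible divisor of $|L_d|$ with ordinary points of
multiplicities $m_1,\ldots,m_r$ at general points, and no other singularity,
exists \emph{if and only if}
\[
\sum_{i=1}^r\binom{m_i+n-1}{n}<N_d .
\]
The point of the theorem is that there is no error term. Once the dimensions
are known, Castelnuovo--Mumford regularity and Bertini's theorem give
smoothness when $e$ exceeds a constant times $d^{n-1}$. Theorem~\ref{main}
holds down to $e=0$, where $E$ consists of a single divisor.

\medskip

For fat points, that is for $I_i=\m^{m_i}$, the equality $\dim E=e$ is the
asymptotic theorem of Alexander and Hirschowitz \cite{ah}. For fat points in
$\p^2$, the whole of Theorem~\ref{main} is due to Mignon \cite{mignon}. For
double points in $\p^n$, the singularities of the general member have been
studied in connection with Waring's problem \cite{cc,mella}.

For arbitrary singularity types, sufficient conditions for existence are known
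on the plane \cite{gls.plane,shustin}, on surfaces \cite{kt} and in $\p^n$
\cite{sw}; see the survey \cite{gls.survey}. They have the right order of
growth in $d$, but involve a constant factor. Several of these constructions
put the singular points in special position, which allows more singularities
of some types, for instance nodes. We do not treat special positions.

The statement on the dimension also needs a proof, since the ideals $I_i$ are
arbitrary. In the plane it was conjectured by Shustin \cite{shustin}. It is
known there for curvilinear schemes \cite{cm} and for singularity schemes of
multiplicity two \cite{roe}. We prove it for every large enough linear
subsystem of $|L_d|$ (Theorem~\ref{rank}). The proof does not use \cite{ah}.

\medskip

We have not tried to optimize $\mathbf d(\ell)$. For points of multiplicity at
most $m$, the proof gives a bound which is polynomial in $m$
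(Remark~\ref{effective}).

\medskip

\noindent\emph{\textbf{Strategy of the proof}}

We let the imposed schemes collide in groups of bounded size, using sums of
staircases as in \cite{hi}. The collisions can be arranged so that each limit
is a \emph{pencil scheme}. Such a scheme consists of a smaller scheme together
with one more linear condition $\lambda=t\lambda'$, and a change of local
coordinates gives $t$ any value.

Suppose that we have produced $g$ pencil schemes, with $g$ of order $d^n$. If
we drop their last conditions, we get a large space $U$ of sections, which is
easy to control. Rado's theorem on independent transversals shows that the $g$
dropped conditions are independent on $U$ for general $t_1,\ldots,t_g$. This
gives the dimension.

As in \cite{mignon}, smoothness comes from Bertini's theorem applied to a
large system which appears after specialization. If $e=0$, then
$\dim\p(U)=g$, and the divisor selected by $(t_1,\ldots,t_g)$ determines the
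$t_i$. It is therefore a general member of $\p(U)$, and it is smooth outside
the imposed points.

\medskip

When the collided schemes are separated again, unwanted singular points might
come out of the collisions. To exclude this, we divide the schemes into two
halves, either of which suffices for the preceding argument. When both halves
collide, an unwanted singular point has to tend to the support of the first
half, and also to the support of the second. These supports are disjoint.

\medskip

\noindent\emph{\textbf{Contents}}

Section~\ref{sec.prelim} introduces the families of finite schemes and three
specializations. Pencil schemes are constructed in Section~\ref{sec.pencil}.
The dimension is computed in Section~\ref{sec.rank}.
Section~\ref{sec.many} treats unions which contain many pencil schemes, and
Section~\ref{sec.proof} deduces the general case.

\section{Finite schemes on a projective variety}\label{sec.prelim}

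This section fixes the language for general unions of finite schemes, for
their limits, and for the singularities which they impose.

\subsection{Models and copies}

A \emph{model} is an ideal $I\subset\m$ of finite colength. It contains
$\m^{|I|}$. A \emph{copy} of $I$ is a subscheme of $X$, supported at one point
$P$, whose ideal is carried to $I$ by some isomorphism
$\widehat\cO_{X,P}\simeq R$.

For $\kappa\geq2$, a \emph{frame} of order $\kappa$ is a closed embedding
$\Spec R/\m^\kappa\to X$ together with a trivialization of the pull-back of
$L_d$. Frames form a principal bundle over $X$ under a connected group, hence
an irreducible variety. A frame $\varphi$ gives a linear map
\[
j_\varphi:H^0(X,L_d)\longrightarrow R/\m^\kappa ,
\]
and a copy $\varphi(I)$ of each model $I\supset\m^\kappa$. A section $s$
vanishes on $\varphi(I)$ if and only if $j_\varphi(s)\in I/\m^\kappa$. Every
copy of $I$ is obtained in this way, so the copies of $I$ form an irreducible
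constructible subset of the Hilbert scheme of $X$.

Let $\bI=(I_1,\ldots,I_r)$ be a list of models. Its \emph{length} is
$|\bI|=\sum|I_i|$. A \emph{general union} for $\bI$ is a scheme
$Z=Z_1\cup\cdots\cup Z_r$, where $(Z_1,\ldots,Z_r)$ is a general $r$-tuple of
copies of $I_1,\ldots,I_r$. We write $H(\bI)$ for the closure, in the Hilbert
scheme, of the set of disjoint unions of such copies. It is an irreducible
projective variety. All the properties considered below are constructible, so
they hold for a general union as soon as they hold on a dense set.

For a subspace $V\subset H^0(X,L_d)$, we write $V(-Z)$ for the kernel of the
restriction map $V\to H^0(Z,L_d|_Z)$.

\subsection{Specializations}

We say that $\bI$ \emph{specializes} to $\bJ$ if $H(\bJ)\subset H(\bI)$. This
relation is transitive, and it is preserved when the same models are appended
to both lists.

Suppose given a flat family over $\C$ of finite subschemes of $\C^n$. Suppose
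that the fibres over $t\neq0$ are disjoint unions of copies of the $I_i$, and
that the fibre over $0$ is defined by a model $J$ at the origin. Then $\bI$
specializes to $J$. Indeed, any copy of $J$ in $X$ is the image of the central
fibre under an analytic chart, and this chart also transports the nearby
fibres.

Rename the coordinates $x$, $y$ and $z=(z_1,\ldots,z_{n-2})$. If $n=2$ there
is no $z$. A monomial model $I$ is described by its \emph{height function}
$F:\N\times\N^{n-2}\to\N$, defined by
\[
x^iy^jz^\nu\in I\iff i\geq F(j,\nu).
\]
It has finite support and is non-increasing in each variable. Operations and
inequalities on multi-indices are taken componentwise.

\begin{lemma}\label{special}
$i)$ Let $I$ be a model, and let $h$ be the least integer with
$\m^h\subset I$. Then $I$ specializes to a monomial model which contains
$\m^h$ but not $y^{h-1}$.

$ii)$ Two monomial models with height functions $F$ and $F'$ specialize to the
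model with height function $F+F'$.

$iii)$ Let $b,c_1,\ldots,c_{n-2}$ be positive integers. The monomial model
with height function $F$, repeated $b\prod c_i$ times, specializes to the
model with height function $(j,\nu)\mapsto F(\fl{j/b},\fl{\nu/c})$.
\end{lemma}

\begin{proof}
$i)$ The space $\m^{h-1}/\m^h$ is spanned by powers of linear forms. After a
linear change of coordinates we may thus assume that $y^{h-1}\notin I$. Give
the variables positive integer weights, the largest being that of $y$, such
that the monomials of degree less than $h$ have distinct weights. Under the
corresponding one-parameter group, $I$ tends to the ideal spanned by $\m^h$
and by the monomials of lowest weight in the nonzero elements of $I/\m^h$.
Among monomials of degree less than $h$, the largest weight is that of
$y^{h-1}$. Since $y^{h-1}\notin I$, it does not lie in the limit.

$ii)$ Translate the second scheme by $t$ along the $x$-axis. The ideal of the
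union is
$\bigoplus_{j,\nu}x^{F(j,\nu)}(x-t)^{F'(j,\nu)}y^jz^\nu\,\C[x]$.
This formula defines a flat family over the whole $t$-line.

$iii)$ Translate the scheme by $(0,t,\ldots,t)$ and take its inverse image
under the finite flat map
$(x,y,z)\mapsto(x,y^b,z_1^{c_1},\ldots,z_{n-2}^{c_{n-2}})$. For $t\neq0$ the
map is \'etale over the support, and we get $b\prod c_i$ disjoint copies. For
$t=0$ we get the announced model.
\end{proof}

\subsection{Singularities imposed by a model}\label{types}

Let $I\supset\m^\kappa$ be a model, and let $\Omega$ be a dense Zariski open
subset of $I/\m^\kappa$. A divisor $D=\{s=0\}$ has \emph{type $\Omega$} along
a copy $Z$ of $I$ if there is a frame $\varphi$ with $\varphi(I)=Z$ and
$j_\varphi(s)\in\Omega$.

\medskip

\noindent\textbf{Examples.} Suppose that $|I|\leq\ell$ and
$\kappa\geq\ell^n+2$.

$1^\circ)$ Let $\mu=\mu(I)$ be the smallest Milnor number
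$\dim R/(\partial_1u,\ldots,\partial_nu)$ of an element $u\in I$. Since
$\sum x_i^\ell\in I$, we have $\mu\leq\ell^n$. By Nakayama's lemma, $u$ has
Milnor number at most $\mu$ if and only if
$(\partial_1u,\ldots,\partial_nu)+\m^{\mu+1}$ has colength at most $\mu$. So
the elements of $I$ with Milnor number $\mu(I)$ are those lying over a dense
open subset of $I/\m^\kappa$.

$2^\circ)$ For $I=\m^m$, the elements defining an ordinary point of
multiplicity $m$ are those lying over a dense open subset of $I/\m^\kappa$.

$3^\circ)$ Let $I=I(f)$ and $\mathfrak t=(f,\partial_1f,\ldots,\partial_nf)$.
The set $I$ is an ideal, with $(f)+\mathfrak t^2\subset I\subset\mathfrak t$.
For $u\in I$, consider the condition that
$u,\partial_1u,\ldots,\partial_nu$ span $\mathfrak t/\m\mathfrak t$. It
depends only on $u$ modulo $\m^{\ell+2}$, it is open, and $f$ satisfies it.
When it holds, $u$ and $f$ have the same Tjurina algebra. By the Mather--Yau
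theorem \cite{my}, they then define isomorphic germs.

\section{The pencil lemma}\label{sec.pencil}

Here we construct limit schemes in which exactly one linear condition can be
moved by a change of coordinates.

\begin{definition}\label{defpencil}
A model $T$ is a \emph{pencil model} if there are models
$T^-\subset T\subset T^+$ and a basis $\lambda,\lambda'$ of the dual of
$T^+/T^-$ with the following property. For every $t\in\C$, the space
\[
T(t)=\{u\in T^+\mid\lambda(u)=t\lambda'(u)\}
\]
is the image of $T$ under an automorphism of $R$, and $T(0)=T$.
\end{definition}

Thus $|T^+|=|T|-1$ and $|T^-|=|T|+1$. For $n=2$ the simplest example is
$T=(y,x^2)$, with $T(t)=(y+tx,x^2)$. A power of $\m$ is never a pencil model,
because it is invariant under all automorphisms.

The \emph{steps} of a height function $F$ are the integers
\[
\delta F(j,\nu)=F(j-1,\nu)-F(j,\nu)\geq0\qquad(j\geq1).
\]

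\begin{lemma}\label{step}
Let $T$ be a monomial model with height function $F$, and let $a\geq1$.
Suppose that one step $\delta F(j_0,\nu_0)$ equals $a+1$ and that all the
other steps are at most $a-1$. Then $T$ is a pencil model.
\end{lemma}

\begin{proof}
Let $\theta_t$ be the automorphism which sends $y$ to $y+tx^a$ and fixes $x$
and $z$. Put $i_0=F(j_0,\nu_0)$ and
\[
\alpha=x^{i_0}y^{j_0}z^{\nu_0}\in T,\qquad
\beta=x^{i_0+a}y^{j_0-1}z^{\nu_0}\notin T .
\]
For a monomial $w=x^iy^jz^\nu$ of $T$ we have
\[
\theta_t(w)=w+\sum_{k=1}^j\binom jk t^kw_k,\qquad
w_k=x^{i+ka}y^{j-k}z^\nu .
\]
The difference $F(j-k,\nu)-F(j,\nu)$ is a sum of $k$ steps. It is at most
$ka$, unless $k=1$ and $(j,\nu)=(j_0,\nu_0)$. Hence $w_k\in T$, with the
single exception $w=\alpha$, $k=1$, for which $w_k=\beta$. Moreover $w_k$ is
never equal to $\alpha$: if $(j-k,\nu)=(j_0,\nu_0)$, then
$i\geq i_0-k(a-1)$, so that $i+ka>i_0$.

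Put $T^+=T\oplus\C\beta$. For $u\in T^+$, let $\lambda(u)$ be the coefficient
of $\beta$ in $u$, and let $\lambda'(u)$ be $j_0$ times the coefficient of
$\alpha$. We have shown that $\theta_t(T)\subset T(t)$. These spaces have the
same codimension in $R$, so they are equal. Finally $T^+=T+\theta_1(T)$ and
$T^-=\ker\lambda\cap\ker\lambda'=T\cap\theta_1(T)$ are ideals contained in
$\m$.
\end{proof}

\begin{lemma}[Pencil lemma]\label{pencil}
Let $I$ be a monomial model of colength at most $\ell$, which contains $\m^h$
but not $y^{h-1}$. For some $K\leq6\ell^2$, the model $I$ repeated $K$ times
specializes to a pencil model.
\end{lemma}

\begin{proof}
Let $G$ be the height function of $I$. The hypothesis gives
\begin{equation}\label{top}
\delta G(h,0)=1,\qquad
\delta G(j,\nu)=0\ \text{ if $j\geq h$ and }(j,\nu)\neq(h,0).
\end{equation}
Let $\sigma\geq1$ be the largest step of $G$. Let $j_1$ be the least $j$ for
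which some $\delta G(j,\nu)$ equals $\sigma$, and let $\nu_1$ be a minimal
multi-index with $\delta G(j_1,\nu_1)=\sigma$. Put $c=\nu_1+(1,\ldots,1)$ and
\begin{gather*}
G_1(j,\nu)=G(\fl{j/h},\nu),\qquad G_2(j,\nu)=G(\fl{j/j_1},\fl{\nu/c}),\\
F=2(\sigma+1)\,G_1+2\,G_2 .
\end{gather*}
By Lemma~\ref{special}, the model with height function $F$ is a specialization
of $I$ repeated $K=2(\sigma+1)h+2j_1\prod c_i$ times. We have
$\sigma,h\leq\ell$. The monomial $y^{j_1-1}z^{\nu_1}$ is not in $I$, and
neither are its $j_1\prod c_i$ divisors. So $j_1\prod c_i\leq\ell$ and
$K\leq6\ell^2$.

The step $\delta G_1(j,\nu)$ equals $\delta G(j/h,\nu)$ if $h$ divides $j$,
and is zero otherwise. The step $\delta G_2(j,\nu)$ equals
$\delta G(j/j_1,\fl{\nu/c})$ if $j_1$ divides $j$, and is zero otherwise. Put
$a=2\sigma(\sigma+1)+1$. There are three cases.

\smallskip

\noindent$\bullet$ At $(hj_1,\nu_1)$ we have $\delta G_1=\sigma$ and
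$\delta G_2=1$. So $\delta F=a+1$.

\smallskip

\noindent$\bullet$ Let $(j,\nu)$ be another point with $\delta G_1=\sigma$. By
the choice of $j_1$ and $\nu_1$, either $j>hj_1$, or $j=hj_1$ and
$\nu\not\leq\nu_1$. In the second case $\fl{\nu/c}\neq0$. In both cases
\eqref{top} gives $\delta G_2=0$. So $\delta F=a-1$.

\smallskip

\noindent$\bullet$ At all remaining points,
$\delta F\leq2(\sigma+1)(\sigma-1)+2\sigma<a-1$.

\smallskip

Lemma~\ref{step} applies.
\end{proof}

\begin{corollary}\label{many}
Let $p$ be the number of monomial models of colength at most $\ell$. Every
list of $r$ models of colengths at most $\ell$ specializes to a list of models
of colengths at most $6\ell^3$, among which at least $r/(6\ell^2)-p$ are pencil
models.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{special}~$i)$ to each model. If a monomial model then occurs
$r'$ times, Lemma~\ref{pencil} produces from it at least $\fl{r'/(6\ell^2)}$
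pencil models.
\end{proof}

\section{An asymptotic maximal rank theorem}\label{sec.rank}

We first compute the rank of the restriction map up to an error of order
$d^{n-1}$. The pencil models then remove the error. Throughout this section
$d\geq1$.

\begin{lemma}\label{jets}
There is a positive integer $C_0$, depending only on $X$, $L$ and $M$, with
the following property. If $k\geq1$ and $V\subset H^0(X,L_d)$ has dimension
greater than $C_0kd^{n-1}$, then $V$ maps onto $L_d\otimes\cO_X/\m_P^k$ for a
general point $P$.
\end{lemma}

\begin{proof}
Suppose that this map is surjective at no point. On a small coordinate ball
its rank is constant. Its cokernel then gives a nonzero linear differential
operator with holomorphic coefficients, of some order $b<k$, which kills $V$.
Choose a point $P$ where the principal symbol of this operator is nonzero.
Regard the symbol at $P$ as a homogeneous operator $\Delta$ with constant
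coefficients. It kills the leading form at $P$ of every element of $V$.

Let $S_j$ be the space of forms of degree $j$ in $n$ variables. The map
$\Delta:S_j\to S_{j-b}$ is onto, since its transpose is the multiplication by a
nonzero polynomial. Fix a very ample divisor $A$. A nonzero section of $L_d$
vanishes at $P$ to order at most $L_d\cdot A^{n-1}\leq C_1d$, for a fixed
positive integer $C_1$. Filtering $V$ by the order of vanishing at $P$, we get
\[
\dim V\leq\sum_{j=0}^{C_1d}(\dim S_j-\dim S_{j-b})
\leq b\dim S_{C_1d}\leq k(C_1d+1)^{n-1}.
\]
So $C_0=(C_1+1)^{n-1}$ works.
\end{proof}

\begin{lemma}\label{rough}
Let $V\subset H^0(X,L_d)$, and let $Z$ be a general union for a list $\bI$ of
models of colengths at most $k$. Put $c=C_0k^2d^{n-1}$. The map
$V\to H^0(Z,L_d|_Z)$ is surjective if $|\bI|\leq\dim V-c$, and injective if
$|\bI|\geq\dim V+c$.
\end{lemma}

\begin{proof}
Impose the copies one after another. Each model contains $\m^k$. By
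Lemma~\ref{jets}, as long as the current space has dimension greater than
$c/k$, the next copy imposes independent conditions on it. This proves the
first assertion.

The copies imposed during this first stage have total length at most $\dim V$.
If $|\bI|\geq\dim V+c$, at least $c/k$ copies remain, and the current space has
dimension at most $c/k$. Each remaining copy has general support, so it lowers
the dimension unless the space is already zero.
\end{proof}

We use Rado's theorem \cite{rado} in the following form. Let
$\Lambda_1,\ldots,\Lambda_g$ be finite subsets of a vector space. If
$\bigcup_{i\in A}\Lambda_i$ has rank at least $\#A$ for every
$A\subset\{1,\ldots,g\}$, then one can choose one vector in each $\Lambda_i$
so that the $g$ chosen vectors are linearly independent.

\begin{theorem}\label{rank}
For every $\ell$ there is a constant $C(\ell)$, depending also on $X$, $L$ and
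$M$, with the following property. Let $V\subset H^0(X,L_d)$ be a subspace of
dimension at least $C(\ell)d^{n-1}$. Let $Z$ be a general union for a list of
models of colengths at most $\ell$. Then $V\to H^0(Z,L_d|_Z)$ is injective or
surjective.
\end{theorem}

\begin{proof}
Put $v=\dim V$. If the length of the list is less than $v$, append copies of
$\m$. If it is greater, discard some models and enlarge one ideal. We may thus
assume that the length is $v$, and we must show that $V(-Z)=0$.

Put $k=6\ell^3+1$ and $c=C_0k^2d^{n-1}$. The list has at least $v/\ell$ terms.
If $C(\ell)$ is large enough, Corollary~\ref{many} specializes it to a list
$(T_1,\ldots,T_g,J_{g+1},\ldots,J_{r})$ of models of colengths less than $k$,
where the $T_i$ are pencil models and
\[
g\geq3c+2 .
\]
By semicontinuity, it suffices to find one disjoint union $Z$ for this list
with $V(-Z)=0$.

Choose general frames $\varphi_1,\ldots,\varphi_{r}$ of order $k$. For
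$A\subset\{1,\ldots,g\}$ put
\[
Z_A=\bigcup_{i\in A}\varphi_i(T_i^-)\ \cup
\bigcup_{i\leq g,\ i\notin A}\varphi_i(T_i^+)\ \cup\
\bigcup_{i>g}\varphi_i(J_i).
\]
This is a general union of length $v-g+2\#A$. By Lemma~\ref{rough}, the space
$U=V(-Z_\emptyset)$ has dimension $g$. Through $j_{\varphi_i}$, the two linear
forms attached to $T_i$ define forms $\lambda_i,\lambda_i'$ on $U$. The rank
of the family $(\lambda_i,\lambda_i')_{i\in A}$ is
$\rho(A)=g-\dim V(-Z_A)$. We claim that $\rho(A)\geq\#A$.

\smallskip

\noindent$\bullet$ If $2\#A\leq g-c$, then $\rho(A)=2\#A$ by
Lemma~\ref{rough}.

\noindent$\bullet$ If $2\#A\geq g+c$, then $\rho(A)=g$ by the same lemma.

\noindent$\bullet$ Otherwise $A$ has a subset with $\fl{(g-c)/2}$ elements,
and the first case gives $\rho(A)\geq g-c-1\geq(g+c)/2>\#A$.

\smallskip

By Rado's theorem, some choice of one form in each pair is a basis of $U^*$.
Hence the polynomial
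$\det(\lambda_1-t_1\lambda_1',\ldots,\lambda_g-t_g\lambda_g')$ has a nonzero
coefficient. For general $(t_1,\ldots,t_g)$, no nonzero element of $V$
vanishes on
$\bigcup_{i\leq g}\varphi_i(T_i(t_i))\cup\bigcup_{i>g}\varphi_i(J_i)$.
Each $\varphi_i(T_i(t_i))$ is a copy of $T_i$, so this is the required union.
\end{proof}

\begin{remark}
The exponent $n-1$ cannot be lowered. On $\p^n$, a double point never imposes
independent conditions on the forms of degree $d$ which omit one variable.

Characteristic zero is also necessary. In characteristic $q>0$, take $X=\p^2$,
$d=qb$, and $b(b+3)/2$ copies of $(x^q,y^q)$. Their total length exceeds
$N_d$. But their supports lie on a curve of degree $b$, and the $q$-th power
of its equation vanishes on all the copies.
\end{remark}

\section{Systems with many pencil schemes}\label{sec.many}

When a fixed proportion of the length is carried by pencil models, the unique
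divisor through a general union is a general member of a much larger system.
The usual Bertini theorems then apply to it.

\begin{proposition}\label{bertini}
Fix $\kappa\geq2$ and $\gamma>0$. For $d$ large enough, the following holds.
Let $(T_1,\ldots,T_g,I_{g+1},\ldots,I_r)$ be a list of length $N_d-1$, whose
models have colengths less than $\kappa$. Suppose that the $T_i$ are pencil
models and that $g\geq\gamma N_d$. For $i>g$, let $\Omega_i$ be a dense open
subset of $I_i/\m^\kappa$.

Then a general union $Z=Z_1\cup\cdots\cup Z_r$ lies on exactly one divisor
$D\in|L_d|$. This divisor is reduced, irreducible and smooth outside
$\Supp Z$, and it has type $\Omega_i$ along $Z_i$ for every $i>g$.
\end{proposition}

\begin{proof}
Fix $b$ such that $L^b$ is very ample. For large $d$, the number $N_d$ is a
polynomial of degree $n$ in $d$. So Theorem~\ref{rank} applies to
$H^0(L_d)$ and to $H^0(L_{d-b})$, for all models of colength at most
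$\kappa^n$. We may also assume that $g\geq N_d-N_{d-b}$, that
$g\geq\kappa^n$, and that $g\geq2C_0d^{n-1}$.

Choose general frames $\varphi_1,\ldots,\varphi_r$ of order $\kappa$, and put
\[
Z^+=\bigcup_{i\leq g}\varphi_i(T_i^+)\cup\bigcup_{i>g}\varphi_i(I_i),
\qquad U=H^0(X,\cI_{Z^+}\otimes L_d).
\]
The length of $Z^+$ is $N_d-1-g$, so $\dim U=g+1$.

\medskip

\noindent$\bullet$ \emph{A general member of $\p(U)$ has the required
properties.} The length of $Z^+$ is at most $N_{d-b}$. Theorem~\ref{rank} and
Serre vanishing give $H^1(\cI_{Z^+}\otimes L_{d-b})=0$. For $i\geq2$ we have
$H^i(\cI_{Z^+}\otimes L_{d-ib})=H^i(L_{d-ib})=0$. By the
Castelnuovo--Mumford lemma, $\cI_{Z^+}\otimes L_d$ is globally generated. So a
general member of $\p(U)$ is smooth outside the finite set $\Supp Z^+$, and in
particular reduced. By Lemma~\ref{jets} with $k=2$, the rational map defined by
$U$ has an image of dimension $n\geq2$. There is no fixed component, so a
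general member is irreducible.

Let $i>g$. If we replace $I_i$ by $\m^\kappa$ in $Z^+$, the length remains at
most $N_d$, so the conditions remain independent. Thus $j_{\varphi_i}$ maps
$U$ onto $I_i/\m^\kappa$, and a general member has type $\Omega_i$ along
$\varphi_i(I_i)$.

\medskip

\noindent$\bullet$ \emph{The divisor through $Z$ is a general member of
$\p(U)$.} For $t\in\C^g$, put
\[
Z(t)=\bigcup_{i\leq g}\varphi_i(T_i(t_i))\cup\bigcup_{i>g}\varphi_i(I_i).
\]
For general frames and general $t$, this is a general union for our list. By
Theorem~\ref{rank} it lies on exactly one divisor $D_t=\{s_t=0\}$. We have
$s_t\in U$ and $\lambda_i(s_t)=t_i\lambda_i'(s_t)$ for all $i\leq g$, where
$\lambda_i,\lambda_i'$ are the forms on $U$ attached to $T_i$.

Fix $i\leq g$, and replace $\varphi_i(T_i(t_i))$ by $\varphi_i(T_i^-)$ in
$Z(t)$. The result is a general union of length $N_d$, so it lies on no
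divisor of $|L_d|$. Hence $\lambda_i(s_t)$ and $\lambda_i'(s_t)$ are not both
zero, and
\[
t_i=\lambda_i(s_t)/\lambda_i'(s_t).
\]
The rational map $t\mapsto D_t$ from $\C^g$ to $\p(U)\simeq\p^g$ is therefore
generically injective, hence dominant.
\end{proof}

\section{Proof of Theorem 1}\label{sec.proof}

We prove a more precise statement, in which the equation of $D$ at each point
is general to any fixed order. Theorem~\ref{main} follows from it, with
$\kappa=\ell^n+2$, by the examples of \S\ref{types}.

\begin{theorem}\label{precise}
Fix $\ell\geq1$ and $\kappa>\ell$. For $d$ large enough, the following holds.
Let $\bI=(I_1,\ldots,I_r)$ be a list of models of colengths at most $\ell$,
and let $\Omega_i$ be a dense open subset of $I_i/\m^\kappa$ for each $i$. Let
$Z=Z_1\cup\cdots\cup Z_r$ be a general union for $\bI$.

Then $E=|\cI_Z\otimes L_d|$ has dimension $e=\max(-1,N_d-1-|\bI|)$. If
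$e\geq0$, a general divisor of $E$ is reduced, irreducible and smooth outside
$\Supp Z$, and it has type $\Omega_i$ along $Z_i$ for every $i$.
\end{theorem}

\begin{proof}
The dimension is given by Theorem~\ref{rank}. Suppose that $e\geq0$. We may
increase $\kappa$ and replace the $\Omega_i$ by their inverse images, so we
assume that $\kappa\geq\max(\ell^n+2,\,6\ell^3+1)$. After shrinking
$\Omega_i$, we may also assume that a divisor of type $\Omega_i$ has Milnor
number $\mu(I_i)$.

\medskip

\noindent$\bullet$ \emph{Reduction to $e=0$.} Suppose the theorem known for
$e=0$, and apply it to the list obtained by appending $e$ copies of $\m$. It
shows that the member of $E$ through $e$ general points has all the required
properties. In particular $E$ has an integral member, so its general member is
integral. Every integral member $D$ is the only member through $e$ general
points of $D$. Hence the rational map $X^e\dashrightarrow E$ is dominant, and
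a general member of $E$ has the required properties. From now on
$|\bI|=N_d-1$.

\medskip

\noindent$\bullet$ \emph{The two specializations.} We have
$r\geq(N_d-1)/\ell$. Divide $\bI$ into two lists $\bI_1$ and $\bI_2$, each with
at least $\fl{r/2}$ terms. By Corollary~\ref{many}, for large $d$, each
$\bI_a$ specializes to a list $\bJ_a$ of models of colengths less than
$\kappa$, with at least $N_d/(13\ell^3)$ pencil models. Put
\[
H_a=H(\bI_a),\qquad Y_a=H(\bJ_a)\subset H_a\qquad(a=1,2).
\]
Let $B\subset H_1\times H_2$ be the open set of pairs $b=(W_1,W_2)$ of
disjoint schemes whose union lies on exactly one divisor $D_b\in|L_d|$. The
map $b\mapsto D_b$ is a morphism.

Apply Proposition~\ref{bertini} to the lists $(\bJ_1,\bI_2)$,
$(\bI_1,\bJ_2)$ and $(\bJ_1,\bJ_2)$. We obtain dense open subsets
\[
B_1\subset Y_1\times H_2,\qquad B_2\subset H_1\times Y_2,\qquad
B_{12}\subset Y_1\times Y_2,
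\]
all contained in $B$, with the following properties.

\smallskip

$i)$ For $b=(W_1,W_2)$ in one of these three sets, $D_b$ is integral and
smooth outside $\Supp(W_1\cup W_2)$.

$ii)$ For $b\in B_1$, the scheme $W_2$ is a disjoint union of copies of the
models of $\bI_2$, and $D_b$ has the prescribed type along each of them. The
same holds for $b\in B_2$, with $W_1$ and $\bI_1$.

\medskip

\noindent$\bullet$ \emph{Irreducibility and types.} Integral divisors form an
open subset of $|L_d|$. By $i)$, $D_b$ is integral for general $b\in B$.

Consider the triples formed by a point $W_1\in H_1$, a frame for each model of
$\bI_2$, and a section $s$. We require that the frames define disjoint copies,
with union $W_2$, that $b=(W_1,W_2)$ lies in $B$, and that $s$ is an equation
of $D_b$. These triples form an irreducible variety. The conditions
$j_{\varphi_i}(s)\in\Omega_i$ define an open subset of it, which is not empty
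by $ii)$. So, for general $b\in B$, the divisor $D_b$ has the prescribed types
along $W_2$. By symmetry the same is true along $W_1$.

\medskip

\noindent$\bullet$ \emph{Smoothness.} Suppose, for a contradiction, that there
is a dense open set $B_0\subset B$ over which $D_b$ has a singular point
outside $\Supp(W_1\cup W_2)$. We call such a point \emph{unassigned}.

Choose a general point $(y_1,h_1,y_2,h_2)$ of
$Y_1\times H_1\times Y_2\times H_2$. Then
\[
(h_1,h_2)\in B_0,\quad (y_1,h_2)\in B_1,\quad (h_1,y_2)\in B_2,\quad
(y_1,y_2)\in B_{12}.
\]
Since $H_a$ is irreducible, there is a smooth irreducible curve $C_a$ with a
morphism to $H_a$ whose image contains $y_a$ and $h_a$. Let $o_a\in C_a$ lie
over $y_a$. Let $S\subset C_1\times C_2$ be the inverse image of $B$. It is an
open set containing $o=(o_1,o_2)$. We keep the notation $D_b$, $W_1$, $W_2$ for
$b\in S$. General points of $S$, of $\{o_1\}\times C_2$ and of
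$C_1\times\{o_2\}$ map into $B_0$, $B_1$ and $B_2$ respectively.

The pairs $(b,Q)\in S\times X$ such that $Q$ is an unassigned singular point
of $D_b$ form a constructible set, which dominates $S$. Let $\Sigma$ be an
irreducible component of its closure which dominates $S$. Every point $(b,Q)$
of $\Sigma$ satisfies $Q\in\Sing D_b$. The map $\Sigma\to S$ is proper, so
there is a point $(o,Q_0)\in\Sigma$. The fibre over $o$ is finite by $i)$.
Hence $\dim\Sigma=2$. We claim that
\begin{equation}\label{claim}
Q_0\in\Supp y_1 .
\end{equation}

Near $(o,Q_0)$, the inverse image of $\{o_1\}\times C_2$ in $\Sigma$ is defined
by one equation. So it contains an irreducible curve $\Gamma$ through
$(o,Q_0)$. This curve is not contained in the fibre over $o$, so it dominates
$\{o_1\}\times C_2$. Let $(b,Q)$ be a general point of $\Gamma$. Then $b$ maps
into $B_1$, and by $i)$ the point $Q$ lies in $\Supp y_1$ or in $\Supp W_2$.

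Let us exclude the second case. Surround the points of $W_2$ by small disjoint
balls and trivialize $L_d$ near their closures. We may assume that an equation
$s_b$ of $D_b$ has no critical point in the closed balls, except possibly at
their centres. By $ii)$, its number of critical points in the balls, counted
with their Milnor numbers, is
\[
\mu_2=\sum_{I_i\text{ in }\bI_2}\mu(I_i).
\]
For $b'\in S$ close to $b$, choose an equation $s_{b'}$ of $D_{b'}$ close to
$s_b$. By conservation of number, it also has $\mu_2$ critical points in the
balls. The scheme $W_2'$ attached to $b'$ lies in the balls. It is again a
disjoint union of copies of the models of $\bI_2$, since this holds on a
cofinite subset of $C_2$. As $s_{b'}$ vanishes on $W_2'$, the points of $W_2'$
already contribute at least $\mu_2$. Therefore $D_{b'}$ has no unassigned
singular point in the balls. The Zariski closure of a constructible set is its
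closure for the usual topology, so $Q\notin\Supp W_2$.

Thus $\Gamma\subset S\times\Supp y_1$, which proves \eqref{claim}. Exchanging
the two halves, we get $Q_0\in\Supp y_2$ for the same point $Q_0$. But $y_1$
and $y_2$ are disjoint, because $(y_1,y_2)\in B$. This contradiction completes
the proof.
\end{proof}

\begin{remark}\label{effective}
Fix $X$, $L$ and $M$. All the lower bounds on $d$ used above are polynomial in
$\ell$, in $\kappa$ and in the number $p$ of Corollary~\ref{many}. In that
corollary, $p$ may be replaced by the number of distinct models in the list.
If $\bI$ has $p$ distinct models, each auxiliary list has $O(p)$ distinct
models. For points of multiplicity at most $m$ we have $p\leq m$ and
$\ell\leq m^n$, so the resulting bound on $d$ is polynomial in $m$.
\end{remark}

\end{document}
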